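\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{mth}{Theorem}
\newtheorem*{stat}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\renewcommand{\d}{{\partial}}
\newcommand{\dbar}{{\bar{\partial}}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Lap}{\Delta}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\bfe}{{\mathbf e}}
\newcommand{\fii}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\tr}{\operatorname{tr}}

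\begin{document}
\title[Nearly invariant subspaces]{Ward's equation and the nearly invariant subspaces of the Fock space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all closed subspaces of the Bargmann--Fock space which are stable under the removal of zeros. Those of finite dimension consist of polynomials times a Gaussian. The other proper ones correspond to strips, half-planes and parabolas. The proof goes through Ward's equation from the theory of random normal matrices, whose solutions we classify without assuming any symmetry or decay. We also obtain a list which contains all infinite-volume Gibbs states of the planar Coulomb gas at the determinantal temperature.
\end{abstract}

\maketitle

Ward's equation was derived by Ameur, Kang and Makarov \cite{AKM} as a constraint on the microscopic limits of normal matrix ensembles. In their paper with Wennman \cite{AKMW} on singular boundary points, it is combined with two further steps. The one-point function is bounded in terms of the solution to an obstacle problem, and Liouville's theorem for subharmonic functions then shows that certain limits must vanish. In this note we use these ideas on a problem in function theory, where there is no ensemble and no droplet is given in advance.

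A space of entire functions is \emph{nearly invariant} if one can divide out any zero of any of its elements without leaving the space. The problem is to find the closed subspaces of the Fock space which have this property. The question was taken up by Aleman, Baranov, Belov and Hedenmalm \cite{ABBH} for general Fock-type spaces. Their structure theory applies to spaces of zero exponential type, and to our knowledge the classical Gaussian case has remained open.

We shall see that the reproducing kernel of a nearly invariant subspace solves Ward's equation. We then show that a solution of infinite rank has a droplet of its own, the zero set of a global solution to the obstacle problem, and that this droplet determines the kernel. The possible droplets are known by a theorem of Sakai.

\subsection*{Notational conventions}
Throughout, $z=x+iy$, $dA=dx\,dy/\pi$ and $\Lap=\d\dbar$. The disc $\{|z-p|<r\}$ is denoted $D(p;r)$, and $D_r=D(0;r)$. The polynomials of degree at most $k$ form the space $\Pol(k)$, with $\Pol(-1)=\{0\}$. Differential equations and inequalities are understood in the sense of distributions. We write $a\lesssim b$ if $a\le Mb$, where the constant $M$ may depend on the kernel under study. Finally, we fix a smooth radial function $0\le\chi\le1$ which equals $1$ near $\overline{D_1}$ and is supported in $D_2$, and we put $\chi_\rho(z)=\chi(z/\rho)$.

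\section{Introduction and main results}

\subsection{Nearly invariant subspaces}
The Fock space $\calF$ consists of the entire functions in $L^2(\mu)$, where $d\mu=e^{-|z|^2}dA$. Its reproducing kernel is $k_w(z)=e^{z\bar w}$.

\begin{defn}
A closed subspace $H\ne\{0\}$ of $\calF$ is \emph{nearly invariant} if for every $\lambda\in\C$,
$$f\in H,\quad f(\lambda)=0\qquad\Longrightarrow\qquad \frac{f(z)}{z-\lambda}\in H.$$
\end{defn}

The elements of such a space have no common zero. Euclidean motions act unitarily on $\calF$, by rotations and by the Weyl translations $f(z)\mapsto f(z+b)e^{-z\bar b-|b|^2/2}$. This action moves the function $|f|^2e^{-|z|^2}$ rigidly and preserves near invariance.

The simplest examples are the spaces
\begin{equation}\label{ell}
\calE_{q,n}=e^{q}\cdot\Pol(n-1),\qquad q\in\Pol(2),\quad |q''|<1,\quad n\ge1.
\end{equation}
Their kernels are those of the finite elliptic Ginibre ensembles.

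\subsection{Conic regions}
By a \emph{global solution} we mean a function $V\ge0$ of class $C^1(\C)$ such that $\Lap V=\1_{\{V>0\}}$. We will use the following facts. Convexity is due to Caffarelli \cite{Ca} and the classification to Sakai \cite{Sa}; see \cite{EFW} for the statement in this form and in all dimensions.

\begin{stat}
Every global solution is convex. If its zero set has interior points, then this set is the plane, a half-plane, a strip, or the convex region bounded by a parabola or an ellipse.
\end{stat}

The unbounded sets in this list will be called \emph{conic regions}. A conic region $S$ is the zero set of only one global solution $W_S$, since the difference of two such solutions is harmonic and vanishes on $S$.

For the plane, a half-plane or a strip we have $W_S=2\dist(\cdot,S)^2$. A parabolic region can be moved to the position
\begin{equation}\label{par}
S_a=\{4y^2+a^3x\le0\},\qquad a>0.
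\end{equation}
Put $\tau=a^2/4$ and $(az+\tau^2)^{1/2}=\xi+i\eta$ with $\xi\ge0$. Then $S_a=\{\xi\le\tau\}$, and outside this set $W_{S_a}$ equals
\begin{equation}\label{Phi}
\begin{split}
\Phi_a(z)&:=2y^2-2\tau ax-\tfrac43\tau^3+\tfrac43\re(az+\tau^2)^{3/2}\\
&=(\xi-\tau)^2\left(2\eta^2/\tau+\tfrac23(2\xi+\tau)\right).
\end{split}
\end{equation}
Indeed, the first expression has Laplacian $1$ there, and the second vanishes to second order on $\d S_a$. Comparing $z\notin S_a$ with the boundary point which has the same $\eta$, we get $\dist(z,S_a)\lesssim(\xi-\tau)(\xi+|\eta|)$. Hence every conic region satisfies
\begin{equation}\label{lin}
\dist(z,S)\lesssim1+W_S(z).
\end{equation}

To a conic region we associate the space
$$\calF_S=\Big\{f\in\calF;\ \sup_{z\in\C}\,|f(z)|^2e^{-|z|^2+W_S(z)}<\infty\Big\}.$$
In particular, $\calF_\C=\calF$.

\subsection{The classification}
The following is our main result.

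\begin{mth}\label{THI}
The nearly invariant subspaces of $\calF$ are precisely the spaces $\calE_{q,n}$ in \eqref{ell} and the spaces $\calF_S$, where $S$ is a conic region.
\end{mth}

The spaces $\calF_S$ can be written down explicitly.

\begin{mth}\label{THII}
Different conic regions give different spaces $\calF_S$, all of infinite dimension. If $S=\{2x\in I\}$, where $I\subset\R$ is a closed interval of positive, possibly infinite, length, then $\calF_S$ has the reproducing kernel
\begin{equation}\label{kstrip}
\frac{e^{z\bar w}}{\sqrt{2\pi}}\int_Ie^{-(z+\bar w-t)^2/2}\,dt.
\end{equation}
If $S=S_a$, the kernel is $\int_0^\infty f_t(z)\overline{f_t(w)}\,dt$, where
\begin{equation}\label{kairy}
f_t(z)=(2\pi)^{1/4}a^{1/2}\,e^{z^2/2+\tau(az+t)+2\tau^3/3}\Ai(az+t+\tau^2).
\end{equation}
\end{mth}

We note a consequence for completeness problems.

\begin{mth}\label{THIII}
Let $G$ be an entire function with infinitely many zeros, all simple, and suppose that $G_\lambda(z)=G(z)/(z-\lambda)$ belongs to $\calF$ for each zero $\lambda$. The system $\{G_\lambda\}$ fails to be complete in $\calF$ if and only if some $G_\lambda$ belongs to $\calF_S$ for a half-plane or a parabolic region $S$.
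\end{mth}

\begin{rems}
(i) The classical models for Theorem \ref{THI} are the description by Hitt \cite{Hi} in the Hardy space and the ordering theorem of de Branges \cite{dB}. In \cite{ABBH} an ordering theorem is proved for Fock-type spaces of zero exponential type, and examples show that it fails for faster growth. We treat only the Gaussian weight, and we do not consider subspaces with common zeros.

(ii) Belov \cite{Be} proved that $\{G_\lambda\}$ is complete when the kernels $\{k_\lambda\}$ form a complete and minimal system. Theorem \ref{THIII} makes no such assumption.

(iii) The kernels in Theorem \ref{THII} are known from random matrix theory. The half-plane gives the edge kernel of Forrester and Honner \cite{FH}. Up to normalization, the strips give the almost Hermitian kernels of Fyodorov, Khoruzhenko and Sommers \cite{FKS}, and the parabolas give the interpolating Airy kernels of Bender \cite{Ben}. For the description of the half-plane space by a growth condition, see \cite{CW} and the references there. What we prove is that there are no further examples.
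\end{rems}

\subsection{Ward's equation}
Let $A$ be an operator on $\calF$ with $0\le A\le 1$. We attach to it the functions
$$L(z,w)=(Ak_w)(z),\qquad K(z,w)=L(z,w)e^{-|z|^2/2-|w|^2/2},\qquad R(z)=K(z,z).$$
If $R>0$ everywhere we also put
$$B(z,w)=\frac{|K(z,w)|^2}{R(z)},\qquad C(z)=\int_\C\frac{B(z,w)}{z-w}\,dA(w).$$
We say that $A$ \emph{solves Ward's equation} if $R>0$ everywhere and
\begin{equation}\label{ward}
\dbar C=R-1-\Lap\log R.
\end{equation}

The solutions which are invariant under translations in one direction were found in \cite{AKM}: up to rotation they are the kernels \eqref{kstrip}. Their hard edge counterparts are studied in \cite{AKMW}. We remove the symmetry assumption. Write $P_{q,n}$ and $P_S$ for the orthogonal projections onto $\calE_{q,n}$ and $\calF_S$, with $P_{q,0}=0$.

\begin{mth}\label{THIV}
An operator $0\le A\le1$ solves Ward's equation if and only if either $A=P_S$ for a conic region $S$, or
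\begin{equation}\label{frac}
A=(1-t)P_{q,n-1}+tP_{q,n}
\end{equation}
with $q$ and $n$ as in \eqref{ell} and $0<t\le1$.
\end{mth}

In particular, every solution of infinite rank is a projection, and so satisfies the mass-one equation $\int B(z,w)\,dA(w)=1$ of \cite{AKM}.

\subsection{Point fields}
Let us call a point field \emph{conic} if it is determinantal with correlation kernel $K$, where $A$ is zero or one of the operators in Theorem \ref{THIV}.

Take radii $\rho_j\to\infty$ and real functions $Q_j\in C^2(D_{\rho_j})$ such that $\Lap Q_j\to1$ locally uniformly. Let $\nu_j$ be a positive measure on $\C$ which equals $e^{-Q_j}dA$ on $D_{\rho_j}$ and is arbitrary elsewhere. Choose any $n_j$ with $\Pol(n_j-1)\subset L^2(\nu_j)$, and pick $n_j$ points with law proportional to
\begin{equation}\label{gas}
\prod_{k<l}|z_k-z_l|^2\,\prod_kd\nu_j(z_k).
\end{equation}
A normal matrix ensemble takes this form when it is rescaled about a moving point near which the Laplacian of the potential is continuous and positive. Nothing is assumed about the droplet.

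\begin{mth}\label{THV}
Every subsequence of the processes \eqref{gas} has a further subsequence which converges in law to a conic point field.
\end{mth}

For a point field on $\C$, let $\calG_r$ be the $\sigma$-algebra generated by the configuration outside $D_r$ and the number of points in $D_r$. We call the field a \emph{Gibbs state} if, for each integer $r\ge1$, the conditional law of the points in $D_r$ given $\calG_r$ is almost surely of the form \eqref{gas}, with a measure $e^{-|z|^2-h}\1_{D_r}dA$ where $h$ is harmonic in $D_r$. The function $h$ stands for the field of the exterior charges. We do not prescribe how it is computed.

\begin{mth}\label{THVI}
Every Gibbs state is a mixture of conic point fields.
\end{mth}

\begin{rem}
Under suitable hypotheses on the droplet one knows which limit occurs. See Hedenmalm and Wennman \cite{HW} and Cronvall and Wennman \cite{CW} for regular edges, and Ameur \cite{A} for the almost Hermitian bulk. Boursier and Lebl\'e \cite{BL} prove uniqueness within a class of ``good'' Gibbs states, for a range of temperatures which includes ours. Theorem \ref{THVI} concerns a single temperature, but has no condition on density, energy or stationarity. On the real line, Bourgade and Huang \cite{BH} characterize the sine and Airy processes by the hierarchy of loop equations. Theorem \ref{THIV} uses only the first equation, together with the determinantal structure.
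\end{rem}

\subsection{Plan of the paper}
In Section \ref{apri} we rewrite Ward's equation as a weak form of near invariance, and deduce estimates for $W=-\log R$. Section \ref{fin} treats the case when $W$ grows at least linearly.

In Section \ref{conv} a Liouville argument shows that $W$ is convex up to logarithmic errors. If $W$ does not grow linearly, it is therefore small along a ray. This lets us construct a droplet $S$ in Section \ref{drop}, and in Section \ref{rigid} we prove that $A=P_S$.

The model spaces are identified in Section \ref{model}, which completes the proofs of Theorems \ref{THI}--\ref{THIV}. Section \ref{fields} deals with point fields.

\section{A priori estimates}\label{apri}

\subsection{Some preliminaries}
Every operator $0\le A\le1$ satisfies
\begin{equation}\label{basic}
R\le1,\qquad|K(z,w)|^2\le R(z)R(w),\qquad\int|K(z,w)|^2\,dA(w)\le R(z).
\end{equation}
The last inequality holds because $A^2\le A$. Splitting the integral at $|z-w|=1$, we get
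\begin{equation}\label{three}
\int\frac{|K(z,w)|^2}{|z-w|}\,dA(w)\le3R(z).
\end{equation}
When $R>0$ it follows that $B(z,w)\le R(w)$, $\int B(z,w)\,dA(w)\le1$ and $|C|\le3$.

We also need the inequality
\begin{equation}\label{div}
\|f/(\cdot-\lambda)\|\le\|f\|,\qquad(f\in\calF,\ f(\lambda)=0).
\end{equation}
For $\lambda=0$ it follows from $\|z^n\|^2=n!$, and a Weyl translation gives the general case.

\subsection{Ward's equation as a division property}
Assume that $R>0$, and put
$$W=-\log R\ge0,\qquad\kappa(z)=\Lap\log L(z,z)\ge0.$$
Thus $\Lap W=1-\kappa$, and Ward's equation says that $\kappa=R-\dbar C$. For fixed $z$ consider the entire functions
$$h_z(w)=\frac{\d}{\d\bar z}\,\frac{L(w,z)}{L(z,z)},\qquad g_z(w)=\frac{h_z(w)}{w-z}.$$
Differentiation shows that $h_z(z)=0$ and $g_z(z)=h_z'(z)=\kappa(z)$. The function $h_z$ lies in the range of $A$.

The vector $u=A^{1/2}k_z$ depends antiholomorphically on $z$, and $L(z,z)=\|u\|^2$. Writing $u'=\dbar u$, we have
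\begin{equation}\label{hz}
h_z=A^{1/2}v_z,\qquad v_z=\frac1{\|u\|^2}\Big(u'-\frac{\langle u',u\rangle}{\|u\|^2}\,u\Big),\qquad\|v_z\|^2=\frac{\kappa(z)}{L(z,z)}.
\end{equation}

\begin{lem}\label{alg}
Suppose that $R>0$. Then Ward's equation holds if and only if
\begin{equation}\label{ward2}
(Ag_z)(z)=g_z(z)
\end{equation}
for all $z$, or equivalently for a dense set of $z$. In particular it holds for the projection onto a nearly invariant subspace, and for the operators \eqref{frac}.
\end{lem}

\begin{proof}
We have $B(z,w)=\frac{L(w,z)}{L(z,z)}\,L(z,w)e^{-|w|^2}$, and $L(z,w)$ is holomorphic in $z$. Since $z\mapsto Ak_z$ is a smooth map into $\calF$, the map $z\mapsto B(z,\cdot)$ is smooth into $L^1\cap L^\infty$. We may therefore differentiate under the integral sign, and obtain
$$\dbar C(z)=B(z,z)+\int\frac{h_z(w)L(z,w)}{z-w}\,d\mu(w)=R(z)-(Ag_z)(z).$$
The right side is continuous. As $g_z(z)=\kappa(z)$, the first assertion follows.

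If $A$ is the projection onto a nearly invariant space $H$, then $R>0$ and $g_z\in H$, so $Ag_z=g_z$. If $A$ is given by \eqref{frac}, then $R>0$ and $g_z\in e^q\cdot\Pol(n-2)$, where $A$ acts as the identity.
\end{proof}

\subsection{Estimates for $\kappa$ and $W$}
The next lemma says that $\Lap W$ is close to $1$ in regions where $W$ is large. In this sense $W$ almost solves the obstacle problem.

\begin{lem}\label{curv}
If $A$ solves Ward's equation, then $0\le\kappa\le1$ and
\begin{equation}\label{kap}
\kappa(z)\le r^{-2}+3r\sup_{D(z;r)}R,\qquad(z\in\C,\ r\ge1).
\end{equation}
Moreover,
\begin{equation}\label{harn}
W(z)\le3W(p)+12|z-p|^2,\qquad|\nabla W(z)|\lesssim1+|z|,\qquad(z,p\in\C).
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\kappa(z)>0$ and put $f=A^{1/2}v_z/\|v_z\|$. Then $f(z)=0$, $\|f\|\le1$ and $|f(w)|^2e^{-|w|^2}\le R(w)$. By \eqref{hz} and \eqref{ward2},
$$\kappa(z)=\langle g_z,Ak_z\rangle\le\|g_z\|\sqrt{L(z,z)}=\sqrt{\kappa(z)}\,\|f/(\cdot-z)\|.$$
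Thus $\kappa(z)\le\int|f(w)|^2|w-z|^{-2}\,d\mu(w)$, which is at most $1$ by \eqref{div}.

To estimate the integral further, we translate so that $z=0$, and write $m=\sup_{D_r}R$. On the unit disc, $|f(w)/w|^2\le em$ by the maximum principle. The annulus $1\le|w|\le r$ contributes at most $2m\log r$, and the rest of the plane at most $r^{-2}$. Since $e+2\log r\le3r$, we get \eqref{kap}.

Now let $s=|z-p|$, and let $U\ge0$ be the harmonic function in $D(p;2s)$ with boundary values $W$. Since $0\le\Lap W\le1$, we have $U-4s^2\le W\le U$. Harnack's inequality $U(z)\le3U(p)$ gives the first part of \eqref{harn}. The second part follows from the interior gradient estimate in $D(z;1+|z|)$.
\end{proof}

\subsection{Comparison of Cauchy transforms}

\begin{lem}\label{comp}
Let $0\le A\le A'\le1$ with $R>0$. Mark the functions attached to $A'$ by a prime, and put $\delta=R'-R$. Then
$$R'(z)\,|C'(z)-C(z)|\le6\delta(z)+2\int\frac{|K'(z,w)|\sqrt{\delta(z)\delta(w)}}{|z-w|}\,dA(w).$$
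\end{lem}

\begin{proof}
The kernel $N=K'-K$ belongs to the operator $A'-A$, so \eqref{basic} and \eqref{three} hold for the pair $N,\delta$. It remains to combine
$$\big|\,|K'|^2-|K|^2\big|\le2|K'||N|+|N|^2$$
with the identity $R'(C'-C)=(R'C'-RC)-\delta C$ and the bound $|C|\le3$.
\end{proof}

\section{Solutions of finite rank}\label{fin}

\begin{prop}\label{finite}
Suppose that $A$ solves Ward's equation and $\liminf_{z\to\infty}W(z)/|z|>0$. Then $A$ has the form \eqref{frac}.
\end{prop}

\begin{proof}
The function $R$ decays exponentially, so $\tr A=\int R\,dA$ is finite. Put
$$b(z)=\int B(z,w)\,dA(w)=\frac{\|Ak_z\|^2}{\langle Ak_z,k_z\rangle}\le1.$$
Since $B(z,w)\le R(w)$, we have
\begin{equation}\label{zC}
zC(z)-b(z)=\int\frac{wB(z,w)}{z-w}\,dA(w)\to0,\qquad(z\to\infty).
\end{equation}
Ward's equation gives
\begin{equation}\label{test}
\int\kappa\chi_\rho\,dA=\int R\chi_\rho\,dA+\int C\,\dbar\chi_\rho\,dA.
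\end{equation}
The right side stays bounded as $\rho\to\infty$, so $\kappa$ is integrable.

The potential $U(z)=\int\log\frac{|z-w|^2}{1+|w|^2}\,\kappa(w)\,dA(w)$ is subharmonic and bounded above by a multiple of $\log(1+|z|^2)$. Hence the mean of $|U|$ over $\{|z|=r\}$ is $O(\log r)$. As $\log L(z,z)\le|z|^2$, the positive part of the harmonic function $\log L(z,z)-U(z)$ has means $O(r^2)$. This function is therefore $2\re q$ for some $q\in\Pol(2)$.

Each $f$ in the range of $A$ satisfies $|f(z)|^2=O(L(z,z))$. By Liouville's theorem, the functions $fe^{-q}$ are polynomials of bounded degree. Let $n-1$ be the largest degree which occurs. We must have $|q''|<1$, since otherwise $2\re q-|z|^2$ is bounded below on a half-strip, and no such $f\ne0$ belongs to $\calF$. Thus $A=P_{q,n}AP_{q,n}$.

Let $\bfe_0,\ldots,\bfe_{n-1}$ be an orthonormal basis of $\calE_{q,n}$ such that $\bfe_je^{-q}$ has degree $j$, and write $\bfe=\bfe_{n-1}$. By the choice of $n$ we have $\langle A\bfe,\bfe\rangle>0$. As $z\to\infty$, the vector $P_{q,n}k_z/\overline{\bfe(z)}$ tends to $\bfe$. This has two consequences. First, $L(z,z)e^{-2\re q(z)}$ is asymptotic to a positive multiple of $|z|^{2n-2}$, so $\int\kappa\,dA=n-1$ by Jensen's formula. Secondly,
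$$b(z)\to b:=\frac{\|A\bfe\|^2}{\langle A\bfe,\bfe\rangle}\ge\langle A\bfe,\bfe\rangle.$$
Letting $\rho\to\infty$ in \eqref{test} and using \eqref{zC}, we find
$$n-1=\tr A-b\le\sum_{j=0}^{n-2}\langle A\bfe_j,\bfe_j\rangle\le n-1.$$
Hence $A\bfe_j=\bfe_j$ for $j\le n-2$. Since $A$ is self-adjoint, $A\bfe=t\bfe$ with $0<t\le1$.
\end{proof}

\section{Approximate convexity of $W$}\label{conv}

\subsection{Plan of this section}
If $V$ is a global solution, the positive part of $2V(z)-V(z+h)-V(z-h)$ is bounded and subharmonic, hence constant. This is a known route to convexity in the plane. For $W$ there are error terms. We correct for them so as to obtain a subharmonic function of logarithmic growth, which can only vary slowly. One correction is the squared logarithm of a distance. It corresponds to the planar $\log^2$ bound for the walk on spheres, cf.\ \cite{BB}.

We use the following facts here and in the next section. If $d$ is the distance to a non-empty closed set, then $\log d$ is superharmonic on $\{d>0\}$, being an infimum of harmonic functions. It is locally Lipschitz there, with $|\d\log d|=1/(2d)$ almost everywhere. Inequalities obtained from these facts by the chain rule are justified by mollifying $\log d$.

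\subsection{Second differences}
In the rest of this section, $A$ solves Ward's equation.

\begin{prop}\label{almost}
For all $z,h\in\C$,
$$2W(z)-W(z+h)-W(z-h)\lesssim\log^2(2+|z|+|h|).$$
\end{prop}

\begin{proof}
Take $T\ge3$ with $W(0)\le3\log T$, and let $|z_0|\le T$ and $0<|h|\le T$. Put
$$\psi(z)=2W(z)-W(z+h)-W(z-h).$$
We must show that $\psi(z_0)\lesssim\log^2T$. All constants below are independent of $T$, $h$ and $z_0$.

Let $d$ be the distance to the set $\{W\le3\log T\}$, so that $d(z)\le|z|$. Lemma \ref{curv} with $r=\min(d,T)$ gives
\begin{equation}\label{kd}
\kappa\le4/\min(d,T)^2,\qquad W\le9\log T+12d^2.
\end{equation}
(When $d<1$ we use $\kappa\le1$.) Write $\kappa=\kappa_1+\kappa_2$, where $\kappa_2=\min(\kappa,4/T^2)$. Then $0\le\kappa_1\le4d^{-2}\1_{\{d<T\}}$.

\smallskip
\emph{Step 1: a subharmonic function.}
The kernel $k(\zeta)=\log|1-h^2/\zeta^2|^2$ is the second difference of $\log|\zeta|^2$. By scaling,
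\begin{equation}\label{kk}
\int_{D_s}|k|\,dA\lesssim|h|^2\log(2+s/|h|)\le T^2\log(2+s/T),
\end{equation}
and $|\nabla k(\zeta)|\lesssim T^2|\zeta|^{-3}$ for $|\zeta|\ge2T$. Define
$$\Pi(z)=\int\big(k(z-w)-k(-w)\big)\kappa_2(w)\,dA(w).$$
Splitting the integral at $|w|=2|z|+4T$, we see that $\Pi$ is continuous and $|\Pi(z)|\lesssim\log(2+|z|)$. Its Laplacian is $\kappa_2(z+h)+\kappa_2(z-h)-2\kappa_2(z)$. Hence
$$\Lap(\psi-\Pi)(z)=\kappa_1(z+h)+\kappa_1(z-h)-2\kappa_1(z)\ge-8d^{-2}\1_{\{d<T\}}.$$

The function $\Lambda=(\log^+(T/d))^2$ satisfies $\Lap\Lambda\ge\frac12d^{-2}\1_{\{d<T\}}$ on $\{d>0\}$. So $\psi-\Pi+16\Lambda$ is subharmonic there. Put
$$\beta(z)=M\big(\log^2T+\log(1+|z|^2)\big).$$
Since $\psi\le2W$, we can by \eqref{kd} choose the constant $M$ so that $\psi\le\beta$ on $\{d\le1\}$ and $\psi-\Pi+16\Lambda<\beta$ on $\{d=1\}$. Then
$$\Psi=\begin{cases}\max(\psi-\Pi+16\Lambda,\ \beta),&d>1,\\ \beta,&d\le1,\end{cases}$$
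is subharmonic in $\C$.

\smallskip
\emph{Step 2: growth.}
We claim that
\begin{equation}\label{gr}
\psi(z)\lesssim T^2+\log(2+|z|).
\end{equation}
If $d(z)\le8T$, this follows from \eqref{kd}. Otherwise put $s=d(z)/2$ and $D=D(z;s)$. On $D$ we have $\kappa\le4/T^2$ and $W\lesssim s^2$. Thus
$$W(\zeta)=|\zeta-z|^2-\int_D\log\frac{|\zeta-w|^2}{s^2}\,\kappa(w)\,dA(w)+U(\zeta),\qquad(\zeta\in D),$$
where $U$ is harmonic and $|U|\lesssim s^2$. Since $|h|\le s/4$, the first and last terms have second differences $O(T^2)$ at $z$. By \eqref{kk}, that of the integral is $O(\log(2+s/T))$. This proves \eqref{gr}.

It follows that $\limsup_{z\to\infty}\Psi(z)/\log|z|\le M'$, where $M'$ does not depend on $T$. For any centre $p$, the function $m_p(s)=\max_{|z-p|\le s}\Psi(z)$ is convex in $\log s$, so its slope never exceeds $M'$. In particular,
\begin{equation}\label{liou}
m_p(T^2)\le m_p(T^{-2})+4M'\log T.
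\end{equation}

\smallskip
\emph{Step 3: choice of the centre.}
Let $n=\lceil T\rceil$. Since $W\ge0$,
$$\sum_{|j|<n}(n-|j|)\,\psi(z_0+jh)=2W(z_0)-W(z_0+nh)-W(z_0-nh)\le2W(z_0)\lesssim T^2.$$
The weights add up to $n^2$. Hence one of the points $p=z_0+jh$ satisfies $\psi(p)\lesssim1$, and $|p-z_0|\le T^2$. By the gradient bound in \eqref{harn}, we have $\psi\lesssim1$ on $D(p;T^{-2})$. Thus $m_p(T^{-2})\lesssim\log^2T$, and \eqref{liou} gives $\Psi(z_0)\lesssim\log^2T$. Finally $\psi(z_0)\le\Psi(z_0)+|\Pi(z_0)|$, which completes the proof.
\end{proof}

\subsection{Application: a ray on which $W$ is small}

\begin{lem}\label{ray}
If $\liminf_{z\to\infty}W(z)/|z|=0$, then there is a unit vector $\omega$ such that $W(t\omega)\lesssim\log^2(2+t)$ for $t\ge0$.
\end{lem}

\begin{proof}
Choose $r_j\to\infty$ and unit vectors $\omega_j\to\omega$ with $W(r_j\omega_j)=o(r_j)$. Put $F_j(t)=W(t\omega_j)$. We apply Proposition \ref{almost} at a point where $F_j$ attains its maximum over $[0,r_j]$, with the step which reaches the nearer endpoint. This gives
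$$\max_{[0,r_j]}F_j\le F_j(0)+F_j(r_j)+O(\log^2r_j)=o(r_j).$$
With $z=h=t\omega_j$, the same proposition gives
$$F_j(t)\le\tfrac12F_j(2t)+O(\log^2(2+t)).$$
Fix $t>0$ and iterate this $l$ times, where $r_j/2<2^lt\le r_j$. Since $\sum_i2^{-i}\log^2(2+2^it)\lesssim\log^2(2+t)$, we obtain
$$F_j(t)\le\frac{2t}{r_j}\max_{[0,r_j]}F_j+O(\log^2(2+t)).$$
Now let $j\to\infty$.
\end{proof}

\section{The droplet of a solution}\label{drop}

In this section and the next, $A$ solves Ward's equation and $\liminf_{z\to\infty} W(z)/|z|=0$. After a rotation, the ray in Lemma \ref{ray} is the negative real axis.

\begin{prop}\label{droplet}
There is a conic region $S$ such that for every $\eps>0$,
\begin{equation}\label{close}
0\le W(z)-W_S(z)\le M_\eps(1+|z|)^\eps,\qquad(z\in\C).
\end{equation}
Moreover, $W_S(z-t)\le W_S(z)$ for $z\in\C$ and $t\ge0$.
\end{prop}

\begin{proof}
\emph{Step 1: a barrier.}
Now let $d$ be the distance to the set
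$$(-\infty,0]\cup\{z;\ W(z)\le3\log(2+|z|)\},$$
and put $\Omega=\{d>3\}$. Again $d(z)\le|z|$. By Lemma \ref{ray} and \eqref{harn},
\begin{equation}\label{off}
W(z)\lesssim\log^2(2+|z|),\qquad(z\notin\Omega).
\end{equation}
If $z\in\Omega$ and $r=d(z)/2$, then each $w\in D(z;r)$ satisfies $|w|\ge r$, and so $R(w)\le r^{-3}$. By \eqref{kap}, $\kappa\le16/d^2$ on $\Omega$.

Fix $0<\eps\le1/4$. On $\Omega$ we consider the positive superharmonic functions
$$\ell=\log d,\qquad p(z)=|z|^\eps\cos\big(\tfrac13\arg z\big),\qquad(|\arg z|<\pi).$$
They satisfy $1<\ell\le\log|z|$ and
$$\tfrac12|z|^\eps\le p\le|z|^\eps,\qquad\Lap p\le-\frac p{100|z|^2},\qquad|\d\log p|\le\frac1{|z|}.$$
By the chain rule,
$$\Lap\sqrt{p\ell}\le-\frac{\sqrt{p\ell}}4\,|\d\log\ell-\d\log p|^2\le-\frac{\sqrt p}{32\,\ell^{3/2}d^2}+\frac{\sqrt{p\ell}}{4|z|^2}.$$
Here $\sqrt p/\ell^{3/2}$ is bounded below and $\sqrt{p\ell}/p$ is bounded above, by positive constants depending on $\eps$. Hence $\Theta=M_1\sqrt{p\ell}+M_2\,p$ satisfies, for suitable constants $M_1,M_2$ depending on $\eps$,
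$$\Lap\Theta\le-\kappa\ \text{ in }\Omega,\qquad\Theta\ge W\ \text{ on }\d\Omega,\qquad0\le\Theta\le M_\eps|z|^\eps.$$

\smallskip
\emph{Step 2: the obstacle problem.}
Let $V_\rho\ge0$ be the solution to $\Lap V_\rho=\1_{\{V_\rho>0\}}$ in $D_\rho$ with boundary values $W$, see \cite{Ca}. The function $V_\rho-W$ is subharmonic where $V_\rho>0$, so $V_\rho\le W$.

On the other hand $\Lap(W-V_\rho)\ge-\kappa$. Thus $W-V_\rho-\Theta$ is subharmonic in $\Omega\cap D_\rho$, and it is non-positive on the boundary. Together with \eqref{off}, this gives
$$0\le W-V_\rho\le M_\eps(1+|z|)^\eps\quad\text{in }D_\rho,$$
with a new constant $M_\eps$ which is independent of $\rho$.

A subsequence of the $V_\rho$ converges in $C^1_{\rm loc}$ to a function $V\ge0$ which obeys the same inequalities for every $\eps$. We have $0\le\Lap V\le1$, and $\Lap V=1$ on $\{V>0\}$. Since $V$ has second derivatives in $L^2_{\rm loc}$, also $\Lap V=0$ almost everywhere on $\{V=0\}$. So $V$ is a global solution. It is convex and grows sublinearly along the negative axis. Hence $V(z-t)\le V(z)$ for all $z$ and all $t\ge0$.

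\smallskip
\emph{Step 3: the zero set has interior points.}
Suppose not. Being convex, the zero set then has measure zero. So $V-|z|^2$ is harmonic, and $V$ is a non-negative quadratic polynomial. By the monotonicity just proved, $V$ depends only on $y$.

We now use the triviality argument of \cite{AKMW}. The function $\log R+V=V-W$ is non-positive and has Laplacian $\kappa\ge0$, so it is constant. Thus $\kappa\equiv0$. By \eqref{hz}, the vectors $A^{1/2}k_z$ then all lie on one complex line, so $\int R\,dA=\tr A\le1$. But $R$ is a positive multiple of $e^{-V}$, which is not integrable. This is a contradiction.

The zero set $S$ of $V$ thus has interior points, and it is unbounded by monotonicity. By Sakai's theorem it is a conic region, and $V=W_S$.
\end{proof}

\section{The droplet determines the solution}\label{rigid}

\subsection{The space $\calF_S$}

\begin{lem}\label{closed}
Let $S$ be any conic region. Each $f\in\calF_S$ satisfies
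\begin{equation}\label{bw}
|f(z)|^2e^{-|z|^2}\le\|f\|^2e^{-W_S(z)}.
\end{equation}
The space $\calF_S$ is closed, and it is nearly invariant if it is not zero.
\end{lem}

\begin{proof}
On $S$, the inequality is the usual pointwise bound in $\calF$. Off $S$, the function $\log|f|^2-|z|^2+W_S$ is subharmonic and bounded above, so the extended maximum principle applies. Closedness follows from \eqref{bw}. Near invariance follows from \eqref{div} and the definition of $\calF_S$.
\end{proof}

From now on $S$ is the region in Proposition \ref{droplet}. Since $R\le e^{-W_S}$, the range of $A$ lies in $\calF_S$. Hence $A\le A':=P_S$, and $A'$ solves Ward's equation by Lemmas \ref{alg} and \ref{closed}. We mark the functions attached to $A'$ by a prime. By \eqref{bw} we have $W_S\le W'\le W$, so \eqref{close} holds for $W'$ as well.

Our aim is the following result.

\begin{prop}\label{equal}
We have $A=P_S$.
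\end{prop}

\subsection{A mean bound for the Cauchy transform}

\begin{lem}\label{flux}
For $\rho\ge2$ we have $\int_{D_\rho}(|C|+|C'|)\,dA\lesssim\rho\log\rho$.
\end{lem}

\begin{proof}
We treat $C$; the proof for $C'$ is the same. Let $d=\dist(\cdot,S)$. By \eqref{lin} there is $c>0$ with $R\lesssim e^{-cd}$. The level curves of $d$ bound convex sets, so each has length at most $2\pi\rho$ inside $D_\rho$. By the coarea formula,
\begin{equation}\label{coarea}
\int_{D_\rho\setminus S}F(d)\,dA\le2\rho\int_0^{\rho+d(0)}F(t)\,dt,\qquad(F\ge0).
\end{equation}

For $z\notin S$ we split the integral defining $C(z)$ at $|w-z|=d(z)/2$. In the inner part we use $B(z,w)\le R(w)$, and in the outer part $\int B\,dA\le1$. Together with $|C|\le3$, this gives $|C|\lesssim1/(1+d)$. By \eqref{coarea}, the set $D_\rho\setminus S$ contributes $O(\rho\log\rho)$.

Next, Ward's equation can be written
$$\1_S-R=\Lap(W-W_S)-\dbar C.$$
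Test this against $\chi_{2\rho}$. The right side gives $O(\rho)$, by \eqref{close} and $|C|\le3$. Also $\int_{D_{4\rho}\setminus S}R\,dA\lesssim\rho$ by \eqref{coarea}. Hence
\begin{equation}\label{bulk}
\int_{S\cap D_{2\rho}}(1-R)\,dA\lesssim\rho.
\end{equation}

We now apply Lemma \ref{comp} to $A$ and the identity operator. The latter has one-point function $1$, Cauchy transform $0$, and a kernel of modulus $e^{-|z-w|^2/2}$. We get
$$|C|\lesssim(1-R)+\gamma*(1-R),\qquad\gamma(\zeta)=e^{-|\zeta|^2/2}/|\zeta|.$$
Therefore
$$\int_{S\cap D_\rho}|C|\,dA\lesssim\int_\C(1-R(w))\,e^{-\dist(w,\,S\cap D_\rho)}\,dA(w).$$
On the right, $S\cap D_{2\rho}$ contributes $O(\rho)$ by \eqref{bulk}, and $D_{2\rho}\setminus S$ contributes $O(\rho)$ by \eqref{coarea}. Outside $D_{2\rho}$ the integrand is at most $e^{-|w|/2}$.
\end{proof}

\subsection{Proof of Proposition \ref{equal}}
Put $\delta=R'-R\ge0$ and $v=W-W'$. For every $\eps>0$ we have $0\le v\le M_\eps(1+|z|)^\eps$. Subtracting the two Ward equations, we obtain
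\begin{equation}\label{diff}
\delta=\Lap v+\dbar(C'-C).
\end{equation}
Testing against $\chi_\rho$ and using Lemma \ref{flux}, we see that $\int_{D_\rho}\delta\,dA=O(\rho^\eps)$ for every $\eps>0$. Hence, for $0<\alpha\le1/4$,
$$X_\alpha:=\int\delta\,\sigma_\alpha\,dA<\infty,\qquad\text{where}\quad\sigma_\alpha(z)=(1+|z|)^{-\alpha}.$$
We shall prove that $X_\alpha\lesssim\alpha X_\alpha$. In the rest of the proof, the constants in $\lesssim$ do not depend on $\alpha$.

\smallskip
\emph{Step 1: estimates in a half-strip.}
Let $\Sigma=\{x\le2,\ |y|\le2\}$. By the monotonicity in Proposition \ref{droplet}, the Weyl translations which move functions to the left map $\calF_S$ into itself. Since $R'(z)$ is the supremum of $|f(z)|^2e^{-|z|^2}$ over the unit ball of $\calF_S$, we get $R'(z-t)\ge R'(z)$ for $t\ge0$. Thus $R'\ge c_0>0$ on $\Sigma$.

At points of $\Sigma$ where $\delta\le c_0/2$ we have $v=-\log(1-\delta/R')\le2\delta/c_0$. At the other points we use $v\lesssim1+|z|$. In both cases
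\begin{equation}\label{vd}
\frac{v(z)}{1+|z|}\lesssim\delta(z),\qquad(z\in\Sigma).
\end{equation}

Next we apply Lemma \ref{comp}. The quantity $2|K'(z,w)|\sqrt{\delta(z)\delta(w)}/|z-w|$ is at most $(\delta(z)+\delta(w))/|z-w|$, which we use for $|z-w|<1$. It is also at most $\delta(z)|K'(z,w)|^2+\delta(w)/|z-w|^2$, which we use for $|z-w|\ge1$. Hence
$$|C'-C|\lesssim\delta+J*\delta\quad\text{on }\Sigma,\qquad J(\zeta)=\min(|\zeta|^{-1},|\zeta|^{-2}).$$
Now $\sigma_\alpha(z)\le\sigma_\alpha(w)(1+|z-w|)^{1/4}$. Since $\Sigma$ has bounded width, it follows that $\int_\Sigma\sigma_\alpha(z)J(z-w)\,dA(z)\lesssim\sigma_\alpha(w)$. Together with \eqref{vd}, this gives
\begin{equation}\label{strip}
\int_\Sigma\Big(\frac v{1+|z|}+|C'-C|\Big)\sigma_\alpha\,dA\lesssim X_\alpha.
\end{equation}

\smallskip
\emph{Step 2: a test function.}
We smooth out the jump of $z^{-\alpha}$ across the negative axis. Fix a smooth function $\theta:\R\to[-1,1]$ with $\theta(y)=\operatorname{sign}y$ for $|y|\ge1/2$. For $|z|>1$ put, with principal branches,
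$$\fii_0(z)=\begin{cases}z^{-\alpha},&x\ge0,\\ (-z)^{-\alpha}\big(\cos\pi\alpha-i\theta(y)\sin\pi\alpha\big),&x<0.\end{cases}$$
The second expression equals $z^{-\alpha}$ when $|y|\ge1/2$. So $\fii=\chi+(1-\chi)\fii_0$ is smooth in $\C$ and holomorphic off $\Sigma$. We have
\begin{equation}\label{phi1}
\sigma_\alpha\lesssim\re\fii\le|\fii|\lesssim\sigma_\alpha,\qquad|\nabla\re\fii|\lesssim\frac{\sigma_\alpha}{1+|z|},
\end{equation}
and
\begin{equation}\label{phi2}
|\dbar\fii|\lesssim\alpha\,\sigma_\alpha\1_\Sigma,\qquad|\Lap\re\fii|\lesssim\frac{\alpha\,\sigma_\alpha}{1+|z|}\,\1_\Sigma.
\end{equation}
Indeed, on $D_2$ the function $\fii-1$ is $O(\alpha)$ in the $C^2$-norm. In the left half-plane,
$$\re\fii_0=\cos\pi\alpha\cdot\re(-z)^{-\alpha}+\theta(y)\sin\pi\alpha\cdot\im(-z)^{-\alpha},$$
and for $|y|\le1/2$ both $\im(-z)^{-\alpha}$ and its gradient are $O(\alpha|z|^{-\alpha-1})$.

\smallskip
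\emph{Step 3: conclusion.}
Test \eqref{diff} against $\fii\chi_\rho$ and take real parts:
$$\int\delta\,\chi_\rho\re\fii\,dA=\int v\,\Lap(\chi_\rho\re\fii)\,dA-\re\int(C'-C)\,\dbar(\fii\chi_\rho)\,dA.$$
Fix $\alpha$ and take $\eps=\alpha/2$. By \eqref{phi1} and Lemma \ref{flux}, the terms in which a derivative falls on $\chi_\rho$ are $O(\rho^{-\alpha/2}+\rho^{-\alpha}\log\rho)$. They disappear as $\rho\to\infty$. The other terms are bounded by means of \eqref{phi2} and \eqref{strip}, and we arrive at $X_\alpha\lesssim\alpha X_\alpha$.

For small $\alpha$ this forces $X_\alpha=0$. So $\delta\equiv0$, which means that the positive operator $P_S-A$ vanishes. \qed

\section{The model spaces: Proof of Theorems \ref{THI}--\ref{THIV}}\label{model}

Propositions \ref{finite}, \ref{droplet} and \ref{equal} show that a solution to Ward's equation either has the form \eqref{frac}, or equals $P_S$ for a conic region $S$ which satisfies \eqref{close}. It remains to see that every conic region occurs.

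\subsection{Comparison of conic regions}

\begin{lem}\label{PL}
If $S$ and $S^*$ are conic regions and $W_S-W_{S^*}\lesssim(1+|z|)^{1/4}$, then $S^*\subset S$.
\end{lem}

\begin{proof}
The function $W_S-W_{S^*}$ is subharmonic off $S$ and non-positive on $S$. Its positive part is thus subharmonic in $\C$, vanishes on a ray, and has order less than $1/2$. By the Phragm\'en--Lindel\"of principle it is zero.
\end{proof}

\subsection{Strips and half-planes}
Let $f_t(z)=(2\pi)^{-1/4}e^{zt-z^2/2-t^2/4}$. The Bargmann transform $\mathcal Tc=\int c(t)f_t\,dt$ is unitary from $L^2(\R)$ onto $\calF$. Given an interval $I$ as in Theorem \ref{THII}, put $H=\mathcal T(L^2(I))$. The kernel of $H$ is $\int_If_t(z)\overline{f_t(w)}\,dt$, which is \eqref{kstrip}.

We check that $H$ is nearly invariant. Suppose that $c\in L^2(I)$ and $\mathcal Tc(\lambda)=0$. By \eqref{div} we can write $\mathcal Tc=(z-\lambda)\mathcal Tc_1$ with $c_1\in L^2(\R)$. For $\phi\in C_0^\infty(\R)$ we have $(\mathcal T\phi)'=\mathcal T(t\phi/2+\phi')$. Taylor expansion shows that $\langle zf,g\rangle=\langle f,g'\rangle$ whenever $zf$, $g$ and $g'$ belong to $\calF$. Taking $f=\mathcal Tc_1$ and $g=\mathcal T\phi$, we find that
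$$tc_1/2-c_1'-\lambda c_1=c.$$
On each component of $\R\setminus I$, the function $c_1$ is thus a multiple of $e^{t^2/4-\lambda t}$. These components are half-lines and $c_1\in L^2$, so $c_1=0$ off $I$, as required.

It follows that $H=\calF_{S^*}$, where $S^*$ satisfies \eqref{close}. Put $S=\{2x\in I\}$. From \eqref{kstrip} we read off that $W=W_S+O(\log(2+|z|))$. Lemma \ref{PL}, applied twice, gives $S^*=S$.

\subsection{Parabolas}
Now let $f_t$ be given by \eqref{kairy}, and again put $\mathcal Tc=\int c(t)f_t\,dt$. We use standard facts about the Airy function, see \cite{VS}. The map $c\mapsto\sqrt a\int c(t)\Ai(as+t)\,dt$ is unitary on $L^2(\R)$. The contour integral for $\Ai$ gives
$$\frac1{\sqrt\pi}\int_\R e^{-(z-s)^2}\Ai(as+t)\,ds=e^{\tau(az+t)+2\tau^3/3}\Ai(az+t+\tau^2).$$
Thus $\mathcal T$ is the composition of this map with the Bargmann transform, written in the form $\psi\mapsto(2/\pi)^{1/4}e^{z^2/2}\int\psi(s)e^{-(z-s)^2}ds$. So $\mathcal T$ is unitary onto $\calF$. Put $H=\mathcal T(L^2(0,\infty))$.

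By Airy's equation, $a\,\d_zf_t=(\d_t^2+2\tau\d_t-t)f_t$. If $\mathcal Tc=(z-\lambda)\mathcal Tc_1$, the previous argument therefore gives
$$c_1''+2\tau c_1'-(t+a\lambda)c_1=ac.$$
If $c=0$ for $t<0$, then on that half-line $c_1=e^{-\tau t}Y$, where $Y''=(t+a\lambda+\tau^2)Y$. As $t\to-\infty$, this equation has a basis of solutions asymptotic to
$$|t|^{-1/4}\exp\big(\pm\tfrac{2i}3(-t-a\lambda-\tau^2)^{3/2}\big).$$
Their moduli are $\exp O(|t|^{1/2})$, so $e^{-\tau t}Y$ is square integrable only if $Y=0$. Hence $H$ is nearly invariant, and $H=\calF_{S^*}$ where $S^*$ satisfies \eqref{close}.

We show that $S^*=S_a$. The bound $|\Ai(Z)|\lesssim\exp(-\frac23\re Z^{3/2})$, valid for $|\arg Z|\le\pi$, gives for $t\ge0$
$$|f_t(z)|^2e^{-|z|^2}\lesssim e^{-\Phi_a(z+t/a)}\le e^{-W_{S_a}(z+t/a)}\le e^{-W_{S_a}(z)}.$$
The last inequality holds since $W_{S_a}$ is convex and vanishes on the negative axis. Thus $\mathcal Tc\in\calF_{S_a}$ when $c\in L^2(0,\infty)$ has bounded support. By Lemma \ref{closed}, $H\subset\calF_{S_a}$ and $W\ge W_{S_a}$. Lemma \ref{PL} now gives $S^*\subset S_a$. So $S^*=S_b+z_0$ for some $b>0$ and some $z_0\in S_a$.

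For large positive $x$ we restrict the integral $R(x)=e^{-x^2}\int_0^\infty|f_t(x)|^2dt$ to $t\le1/x$. The asymptotics of $\Ai$ then give $W(x)\le\Phi_a(x)+O(\log x)$. Together with \eqref{close}, this shows that
$$\Phi_b(x-z_0)=\Phi_a(x)+O(x^{1/4}),\qquad(x\to+\infty).$$
By \eqref{Phi}, the terms of order $x^{3/2}$ give $b=a$, and then those of order $x^{1/2}$ give $\re z_0=0$. Since $z_0\in S_a$, we conclude that $z_0=0$.

\subsection{End of the proofs}
Every conic region can be moved to one of the positions just considered. We have therefore identified all the spaces $\calF_S$, and shown that $P_S$ satisfies \eqref{close} with the same $S$. By Lemma \ref{PL}, the space determines $S$. This proves Theorem \ref{THII}.

The ``only if'' part of Theorem \ref{THIV} was noted at the start of this section. The ``if'' part follows from Lemmas \ref{alg} and \ref{closed}, since $\calF_S\ne\{0\}$.

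The spaces in Theorem \ref{THI} are nearly invariant. Conversely, the projection onto a nearly invariant space solves Ward's equation, and \eqref{frac} is a projection only for $t=1$. This proves Theorem \ref{THI}.

Finally, let $H$ be the closed span of the system in Theorem \ref{THIII}. Its elements have no common zero. Suppose that $G(p)\ne0$. If a finite sum $f=\sum c_\lambda G_\lambda$ vanishes at $p$, then
$$\frac{f(z)}{z-p}=\sum\frac{c_\lambda}{\lambda-p}\,G_\lambda(z).$$
Such sums are dense in $\{f\in H;\ f(p)=0\}$, so by \eqref{div} division at $p$ preserves $H$. The projection onto $H$ thus satisfies \eqref{ward2} on a dense set. It has infinite rank, so $H=\calF_S$ by Theorem \ref{THIV}. The space of a strip is contained in that of a half-plane, and the ``only if'' part follows. Conversely, if one $G_\lambda$ lies in $\calF_S$, then all of them do, and $\calF_S\ne\calF$ for $S\ne\C$. \qed

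\section{Point fields: Proof of Theorems \ref{THV} and \ref{THVI}}\label{fields}

\subsection{Scaling limits}
The compactness argument below is that of \cite{AKM}; we include it since our hypotheses are weaker. We may assume that $n_j\ge1$.

On a fixed disc, $Q_j-|z|^2$ is a harmonic function plus $o(1)$. By a diagonal argument there are polynomials $q_j$ such that $Q_j-|z|^2-2\re q_j\to0$ locally uniformly. The measure $\mu_j=e^{2\re q_j}\nu_j$ then equals $(1+o(1))\mu$ on compact sets. With respect to $\mu_j$, the process \eqref{gas} is determinantal, and its kernel $L_j$ is the reproducing kernel of
$$H_j=e^{-q_j}\cdot\Pol(n_j-1)\subset L^2(\mu_j).$$

By the sub-mean value inequality, the unit vectors of $H_j$ are locally uniformly bounded. So a subsequence of the $L_j$ converges locally uniformly to a positive definite kernel $L$. Given finitely many $c_k,w_k\in\C$, put $f=\sum c_kL(\cdot,w_k)$ and $s=\sum c_k\bar c_lL(w_l,w_k)$. Fatou's lemma gives $\|f\|^2\le s$. Since $s=\langle f,\sum c_lk_{w_l}\rangle$, we get $s\le\|\sum c_lk_{w_l}\|^2$. Thus $L$ is the kernel of an operator $0\le A\le1$.

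The correlation functions converge locally uniformly. By Hadamard's inequality, on a compact set they grow at most exponentially with their order. Hence the processes converge in law to the determinantal field with kernel $K$. We must show that $A$ is zero or solves Ward's equation.

Define $\kappa_j$ and $h_{j,z}$ from $L_j$ as in Section \ref{apri}. Since $H_j$ is stable under division,
\begin{equation}\label{wj}
\kappa_j(z)=\int\frac{h_{j,z}(w)L_j(z,w)}{w-z}\,d\mu_j(w),\qquad\int|h_{j,z}|^2d\mu_j=\frac{\kappa_j(z)}{L_j(z,z)}.
\end{equation}
As in Lemma \ref{curv}, either $\kappa_j(z)=0$ or $\kappa_j(z)\le\int|f(w)|^2|w-z|^{-2}d\mu_j(w)$ for a unit vector $f\in H_j$ with $f(z)=0$. The set $|w-z|\ge1$ contributes at most $1$, and the rest is locally bounded by the maximum principle.

So the functions $\log L_j(z,z)$ are locally bounded above and have locally bounded Laplacians. By Harnack's inequality, either $L\equiv0$ or $L(z,z)>0$ everywhere. In the second case $h_{j,z}\to h_z$ locally uniformly. The set $|w-z|>r$ contributes at most $\sqrt{\kappa_j(z)}/r$ to the first integral in \eqref{wj}. We can therefore pass to the limit and obtain \eqref{ward2}. Theorem \ref{THV} now follows from Theorem \ref{THIV}. \qed

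\subsection{Gibbs states}
The $\sigma$-algebras $\calG_r$ decrease with $r$; let $\calG_\infty$ be their intersection. We apply the backward martingale theorem to a countable convergence-determining class of functions. It shows that almost surely, the conditional laws given $\calG_r$ converge weakly to the conditional law given $\calG_\infty$.

The restrictions of the former laws to $D_r$ have the same limit, and they are of the form \eqref{gas} with $\Lap Q_r=1$. The integrability condition on the polynomials follows from the finiteness of the normalizing constant, by Fubini's theorem. By Theorem \ref{THV}, the conditional law given $\calG_\infty$ is almost surely conic. Taking expectations proves Theorem \ref{THVI}. \qed

\end{document}
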